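\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\cR}{\mathcal R}
\newcommand{\Z}{\mathbf Z}

\begin{document}
\title{Proportion of hyperbolic knots among prime knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It was long expected that almost every prime knot is hyperbolic, when knots are ordered by crossing number. Belousov and Malyutin showed that the proportion of hyperbolic knots among prime knots with at most $n$ crossings does not tend to one. We prove that it tends to zero, and is at most $\exp(-\gamma\sqrt n/\log n)$ for some $\gamma>0$ and all large $n$. The same holds for prime links. Consequently almost every prime knot is a satellite. The proof removes parts of a diagram, stores them as abstract link diagrams, and records their positions in a prime knot.
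\end{abstract}

\maketitle

\section{Introduction}

Knots and links in $S^3$ are counted up to isotopy, without orientations. A non-trivial, non-split link is \emph{prime} if every sphere meeting it transversely in two points bounds a ball which meets it in an unknotted arc. A link is \emph{hyperbolic} if its complement has a complete hyperbolic structure of finite volume. Hyperbolic links are prime. We write $c(D)$ for the number of crossings of a diagram $D$, and $c(L)$ for the crossing number of a link $L$.

Let $P_n$ be the number of prime knots $K$ with $c(K)\le n$, and let $H_n$ be the number of hyperbolic knots among them. Let $P'_n$ and $H'_n$ be the corresponding numbers for links with any number of components.

Of the more than $350$ million prime knots with at most $19$ crossings, only a few hundred are not hyperbolic \cite{Bu}. A well-known conjecture asserted that $H_n/P_n\to1$ (see \cite{Ad,MaA}). Malyutin \cite{MaA} found that it contradicts the additivity of the crossing number, and it was later disproved.

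\begin{thm}[Belousov--Malyutin \cite{BM}, Malyutin \cite{MaB}]\label{thm:old}
Neither $H_n/P_n$ nor $H'_n/P'_n$ tends to $1$.
\end{thm}

This says that non-hyperbolic knots form a small positive proportion for infinitely many $n$. It leaves open whether $H_n/P_n$ converges, and even whether it ever falls below $1/2$. We know of no stronger earlier result. We determine the limit.

\begin{thm}\label{thm:main}
There is a constant $\gamma>0$ such that, for all sufficiently large $n$,
$$\frac{H_n}{P_n}\le\exp\Bigl(-\gamma\frac{\sqrt n}{\log n}\Bigr)
\qquad\text{and}\qquad
\frac{H'_n}{P'_n}\le\exp\Bigl(-\gamma\frac{\sqrt n}{\log n}\Bigr).$$
In particular, both proportions tend to $0$.
\end{thm}

As in \cite{BM,MaA,MaB}, we produce satellites by tying a knot in two parallel strands. The count follows the pattern theorems for walks and diagrams \cite{Ke,ChA}: inserting a pattern at $k$ of $m$ places should give about $\binom mk$ different objects. For knot types there are two obstacles. Different places in a diagram may give the same knot, even if the diagram is minimal. Also, an insertion adds crossings, so the resulting knots need not be counted by $P_n$.

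Our method for the second obstacle resembles a device in N.~Kamada's work on the span of the Jones polynomial \cite{Ka}. There a diagram is taken out of the plane and treated as an \emph{abstract link diagram} \cite{KK}, that is, together with a ribbon surface, whose boundary circles are capped off to give the supporting surface. We treat parts of a diagram in a similar way. Such a part consists of two independent data, an abstract diagram and an embedding of its surface in $S^3$. The abstract diagram has only exponentially many possibilities. The embedding can be recorded in a prime link, using a number of crossings proportional to the number of ends of the part. Thus removing parts with many crossings and few ends saves the crossings needed for the insertions. For the first obstacle, we show that few hyperbolic links have a diagram with few inequivalent places.

No conjecture on the crossing numbers of composite or satellite knots is assumed.

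\begin{cor}\label{cor:sat}
The proportion of satellite knots among prime knots with at most $n$ crossings tends to $1$.
\end{cor}

\begin{proof}
A non-trivial knot is hyperbolic, a torus knot or a satellite \cite{Th}. There are $O(n^2)$ torus knots with at most $n$ crossings, since their genus is at most $n/2$. On the other hand, two-bridge knots give
\begin{equation}\label{eq:lower}
P'_n\ge P_n\ge(2^{n-2}-1)/3
\end{equation}
for $n\ge4$ \cite{ES}. So the assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Definitions}

Diagrams are drawn on a sphere $S^2\subset S^3$ with a collar $S^2\times I$, where $I=[-1,1]$. The link lies in the interior of the collar, and in $S^2\times\{0\}$ away from the crossings. The \emph{edges} and \emph{faces} of a diagram are those of its underlying $4$-valent graph. A minimal diagram of a hyperbolic link is connected and reduced, and all diagrams of hyperbolic links below are assumed to have these two properties.

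Let $D$ be a diagram of a hyperbolic link $L$. Choose an orientation of $L$, and put $G=\pi_1(S^3\setminus L)$, with the base point above $S^2$. Each edge $e$ gives a Wirtinger generator $x_e\in G$. A \emph{meridian} is a conjugate of some $x_e$. We collect some standard facts.

\begin{lem}\label{lem:hyp}
\begin{itemize}
\item[(1)] The centralizer of a meridian is isomorphic to $\Z^2$. The centralizers of two distinct meridians intersect trivially.
\item[(2)] If an isomorphism between the groups of two hyperbolic links takes meridians to meridians, then the links agree up to mirror image.
\item[(3)] $G$ is not a non-trivial amalgamated product over a cyclic group.
\item[(4)] The order of $\mathrm{Out}(G)$ is $O(c(L))$.
\end{itemize}
\end{lem}

\begin{proof}
The group $G$ is a torsion-free lattice in $PSL_2(\mathbf C)$. Each parabolic fixed point is fixed by exactly one meridian, and its stabilizer is the centralizer of that meridian. This gives (1). Mostow--Prasad rigidity gives (2). A splitting as in (3) would give an essential sphere, disk or annulus in the exterior of $L$. Finally, $\mathrm{Out}(G)$ is the isometry group of the complement. The volume of the complement is $O(c(L))$ (see \cite{La}), and volumes of hyperbolic $3$-orbifolds have a positive lower bound. This gives (4).
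\end{proof}

A \emph{patch} of $D$ is a compact connected surface $R\subset S^2$ with non-empty boundary, such that each boundary circle avoids the crossings and meets $D$ transversely in at least four points. Let $c(R)$ be the number of crossings in $R$, and put $b(R)=\sharp(D\cap\partial R)$. The \emph{abstract diagram} of $R$ is the pair $(R,D\cap R)$, with its crossing information, up to orientation-preserving homeomorphism.

\begin{lem}\label{lem:count}
There is a constant $C_0$ such that at most $C_0^{\,t}$ abstract diagrams have $c(R)+b(R)=t$.
\end{lem}

\begin{proof}
The plane graph $(D\cap R)\cup\partial R$ is connected, because $D$ is connected and meets every boundary circle. It has $2c(R)+3b(R)/2$ edges. The number of connected plane graphs is at most exponential in the number of edges \cite{Tu}. So is the number of ways to specify the crossing information and the faces outside $R$.
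\end{proof}

Let $X$ be a non-empty proper subset of the crossings which spans a connected subgraph, and let $\partial X$ be the number of edges with exactly one end in $X$. We form the ribbon surface of $X$ as in \cite{Ka,KK}, taking a small disk around each crossing of $X$ and a thin band along each edge with both ends in $X$. A boundary circle which misses $D$ bounds a disk in a face of $D$, and we cap it off with this disk. If a boundary circle meets $D$ in only two points, we bend it near one of them to create two more. The result is the \emph{supporting patch} $R_X$. It satisfies
\begin{equation}\label{eq:support}
c(R_X)=\sharp X,\qquad b(R_X)\le2\,\partial X .
\end{equation}

A patch or a crossing is \emph{essential} if the meridians $x_e$ of the edges meeting it are not all equal. If $R$ is essential, then the image of $\pi_1((R\times I)\setminus L)$ in $G$ is non-abelian, by Lemma~\ref{lem:hyp}(1). The \emph{class} of $R$ is the set of cyclic subgroups $\{\langle x_e\rangle\mid e\cap R\ne\emptyset\}$, up to simultaneous conjugation. It determines the set of these $x_e$ up to simultaneous conjugation.

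\section{Meridian coloring}

In this section we show that, with few exceptions, every diagram of a hyperbolic link has many essential crossings, and many small patches of distinct classes.

\begin{lem}\label{lem:essential}
For $N\ge2$, at most $\exp(O(N\log N))$ hyperbolic links have a diagram with at most $N$ essential crossings.
\end{lem}

\begin{proof}
Take the Wirtinger presentation. At each inessential crossing, identify the three generators and delete the relation. This does not change the group. Each remaining generator occurs at an essential crossing, since $D$ is connected and $G$ is not cyclic. So $G$ has a presentation with at most $3N$ generators, all meridians, and at most $N$ relations of the form $z=xyx^{-1}$. There are $\exp(O(N\log N))$ such presentations, and Lemma~\ref{lem:hyp}(2) applies.
\end{proof}

We fix a decomposition $T$ of $S^2$ into triangles whose vertices are the midpoints of the edges of $D$. In a face with $r\ge3$ sides, draw the $r$-gon on the midpoints and triangulate it in a zigzag, so that each of its vertices is in at most three triangles. In a face with two sides, join the two midpoints by one arc. There remains a quadrilateral around each crossing, which we cut along the under-strand. Then $T$ has $2c(D)$ vertices and $4c(D)-4$ triangles, and each vertex is in at most ten triangles.

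Color each vertex $a$ of $T$ by the meridian $x_a$ of the edge containing it. An edge or a triangle of $T$ is \emph{essential} if its vertices do not all have the same color.

Each triangle has a patch, called its \emph{site}. For a triangle at a crossing, this is a small disk around the crossing. For a triangle in a face, it is a thin neighborhood of a tripod joining the center to the three vertices. A site has $c\le1$ and $b\le6$, and its meridians are exactly the colors of the triangle. By sliding the ends of the tripods along the edges of $D$, we make distinct sites disjoint. Let $m(D)$ be the number of classes of essential sites.

Let $Z$ be the union of the vertices, the inessential edges and the inessential triangles of $T$. The color is constant on each component of $Z$.

\begin{lem}\label{lem:conn}
The surface $W=S^2\setminus Z$ is connected.
\end{lem}

\begin{proof}
Otherwise some component $Z_0$ of $Z$ separates $S^2$. Let $x$ be its color, and let $U$ be a component of $S^2\setminus Z_0$. The group $G$ has a presentation with one generator for each vertex of $T$. The relations are the equalities along inessential edges and the Wirtinger relations at essential crossings, including the equality of the two over-edges.

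Identify all the generators on $Z_0$ with $x$. At an essential crossing the two under-edges have different colors, by Lemma~\ref{lem:hyp}(1), so the open quadrilateral around the crossing misses $Z$. Hence each relation involves, apart from $x$, only generators in $U$ or only generators outside $U$. Thus $G=G_1*_{\langle x\rangle}G_2$. Every component of $S^2\setminus Z_0$ contains the interior of an essential triangle with a vertex in $Z_0$, and so it contains a vertex whose color is not $x$. Therefore $G_1\ne\langle x\rangle\ne G_2$, contrary to Lemma~\ref{lem:hyp}(3).
\end{proof}

\begin{lem}\label{lem:sites}
For $m\ge1$ and $n\ge2$, at most $\exp(O(m^2\log n))$ hyperbolic links have a diagram $D$ with $c(D)\le n$ and $m(D)\le m$.
\end{lem}

\begin{proof}
We attach to $D$ a short code which determines the link up to mirror image.

The \emph{type} of an ordered tuple of meridians is its class under simultaneous conjugation. Number the types of the triples of colors of essential triangles, with the vertices taken in all orders, from $1$ to $M$. Then $M\le6m$. Number also the types of the pairs of colors of oriented essential edges. There are at most $M$ of them.

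Let $Z_0$ be a component of $Z$, with color $x$. By Lemma~\ref{lem:conn}, a thin neighborhood of $Z_0$ has a single boundary circle, which we orient. It crosses in turn the essential edges with an end in $Z_0$. Let $y_1,\dots,y_r,y_{r+1}=y_1$ be the colors of their other ends. Whenever $y_i\ne y_{i+1}$, the triple $(x,y_i,y_{i+1})$ belongs to an essential triangle. Let $u(Z_0)\in\Z^M$ count these triples by type. Its entries lie between $0$ and $12n$.

The \emph{code} of $D$ consists of $M$ and the following data.
\begin{itemize}
\item[(a)] The action of the permutations of three entries on the numbered triple types. For each such type $(x,y,z)$, whether $x=y$, and if not, the number of the pair type $(x,y)$.
\item[(b)] The set of numbered triple types for which $z=xyx^{-1}$.
\item[(c)] The subspace $\Lambda\subset\mathbf Q^M$ spanned by all the vectors $u(Z_0)$.
\end{itemize}
There are $\exp(O(M\log M))$ possibilities for (a) and (b). Since $\Lambda$ is spanned by at most $M$ of the vectors, there are at most $(12n+1)^{M^2}$ possibilities for (c).

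We explain the meaning of (c). Choose a meridian $\mu_j$ for each component of $L$, with centralizer $A_j\cong\Z^2$. For each numbered pair type, choose a representative whose first entry is some $\mu_j$. By Lemma~\ref{lem:hyp}(1), $G$ acts freely on pairs of distinct meridians. So for a pair $(x,y)$ of a numbered type, there is a unique $F(x,y)\in G$ conjugating the representative to $(x,y)$. If $(x,y,z)$ consists of three distinct meridians and has a numbered type $\tau$, then
$$p_\tau=F(x,y)^{-1}F(x,z)$$
lies in some $A_j$ and depends only on $\tau$. Define a homomorphism $p\colon\Z^M\to\bigoplus_jA_j$ by sending these types $\tau$ to $p_\tau$ and the other types to zero.

Consider a meridian $x$ and a sequence $y_1,\dots,y_{r+1}$, such that all pairs $(x,y_i)$ have numbered types, as do the triples $(x,y_i,y_{i+1})$ with $y_i\ne y_{i+1}$. Let $u$ count these triples. Then $F(x,y_{r+1})=F(x,y_1)p(u)$. So if $(x,y_1)$ and $(x,y_{r+1})$ have the same type, we have
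\begin{equation}\label{eq:close}
y_{r+1}=y_1\quad\Longleftrightarrow\quad p(u)=0 .
\end{equation}
In particular $p(u(Z_0))=0$. The target of $p$ is torsion-free, so $p$ vanishes on $\Lambda\cap\Z^M$.

\begin{clm}\label{clm:hom}
Let $D'$ be a diagram of a hyperbolic link with group $G'$, having the same code as $D$. Then there is a homomorphism $\alpha\colon G\to G'$ which takes each numbered triple type to the type with the same number.
\end{clm}

\begin{proof}
We recolor $T$ by meridians of $G'$, so that each essential triangle keeps the number of its type. Begin with any such coloring of one essential triangle. By (a) and the freeness of the action of $G'$ on pairs, the coloring extends uniquely across an essential edge to the next triangle. Hence it can be continued along any path in $W$.

Continue it once around the circle surrounding a component $Z_0$ of $Z$. The new color on $Z_0$ stays constant. The new colors of the other ends of the edges form a sequence as in (\ref{eq:close}), counted by $u(Z_0)$. This vector lies in $\Lambda$, on whose integer points the homomorphism $p'$ of $D'$ vanishes. So the coloring returns to its initial value, whatever that value was. Since $W$ is a connected planar surface, these circles normally generate $\pi_1(W)$. We therefore obtain a single-valued coloring of the vertices of $T$, constant on each component of $Z$.

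At an inessential crossing the four new colors agree. At an essential crossing the two triangles have the same type and share an essential edge, so the two over-edges receive the same new color. The conjugation relation holds by (b). Thus the new coloring defines $\alpha$.
\end{proof}

Let $\beta\colon G'\to G$ be obtained in the same way. For each essential triangle $\Delta$ of $T$, the map $\beta\alpha$ acts on the colors of $\Delta$ as conjugation by some $g_\Delta\in G$. Triangles which share an essential edge have the same $g_\Delta$, by freeness. By Lemma~\ref{lem:conn}, all the $g_\Delta$ agree. Every color occurs in an essential triangle, so $\beta\alpha$ is an inner automorphism. So is $\alpha\beta$. Thus $\alpha$ is an isomorphism taking meridians to meridians, and Lemma~\ref{lem:hyp}(2) completes the proof.
\end{proof}

\section{Frames}

A \emph{marked diagram} $(D,\cR)$ is a diagram $D$ of a hyperbolic link $L$ with a non-empty finite set $\cR$ of disjoint essential patches. Let $c(\cR)$ and $b(\cR)$ be the sums of $c(R)$ and $b(R)$ over $R\in\cR$. Two marked diagrams are \emph{equivalent} if there are an orientation-preserving homeomorphism $(S^3,L)\to(S^3,L')$ and a bijection $\cR\to\cR'$, such that corresponding patches have the same abstract diagram and their classes correspond under the induced isomorphism of groups.

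\begin{thm}\label{thm:frame}
There is a constant $C>1$ for which one can assign a prime link $L^*$ to every marked diagram $(D,\cR)$ so that the following hold.
\begin{itemize}
\item[(1)] If $L$ is a knot, then $L^*$ is a knot.
\item[(2)] $c(L^*)\le c(D)-c(\cR)+132\,b(\cR)$.
\item[(3)] For every $t$, the marked diagrams with $c(\cR)+b(\cR)\le t$ which give the same link $L^*$ lie in at most $C^t$ equivalence classes.
\end{itemize}
\end{thm}

We first fix some terms. A \emph{tangle} is a ball with two properly embedded arcs. More generally, let $(Y,\ell)$ be a part of a link in $S^3$ cut out by spheres, each meeting the link in four points. We regard it as an orbifold with cone angle $\pi$ along $\ell$. It is \emph{irreducible} if every sphere meeting $\ell$ in zero or two points bounds a ball in $Y$ which misses $\ell$ or meets it in an unknotted arc. A four-pointed sphere is \emph{incompressible} if its punctured version has no compressing disk in $Y\setminus\ell$. By parity, these are the usual orbifold notions. A tangle is \emph{prime} if it is irreducible and has incompressible boundary. We use the following known results.
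\begin{itemize}
\item[(O1)] An orbifold obtained by gluing irreducible orbifolds with incompressible boundary along boundary components is irreducible. Its boundary and the gluing surfaces are incompressible. This is the innermost disk argument of \cite{Li}.
\item[(O2)] A tangle is prime if and only if its double branched cover is irreducible and has incompressible boundary \cite{Li}.
\item[(O3)] An irreducible orbifold as above with incompressible boundary has a minimal family of incompressible tori and four-pointed spheres which cuts it into Seifert fibered and atoroidal \emph{pieces}. This family is unique up to isotopy. A suborbifold with incompressible boundary, whose interior is hyperbolic of finite volume, is isotopic to a piece (Bonahon--Siebenmann \cite{BS}; see also \cite{BMP}).
\end{itemize}

At a vertex of a $4$-valent graph diagram we can insert a given tangle so as to join the four half-edges in any of the three possible pairings. It suffices to rotate its diagram and add at most one crossing.

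Let $\Psi$ be the tangle formed by two parallel copies of an arc tied in a trefoil. It has a diagram with $12$ crossings. It is the union of a tube containing two straight strands and a trefoil exterior, glued along a meridional annulus. So the group of its complement contains the trefoil group. Its double branched cover consists of two trefoil exteriors glued along meridional annuli, which is the exterior of a connected sum of two trefoils. Thus $\Psi$ is prime by (O2). Since this cover is a graph manifold, $\Psi$ contains no hyperbolic piece.

Draw the graph of the octahedron on $S^2$, and let $\Omega$ be obtained from $S^3$ by removing a small open ball around each vertex. As an orbifold, the interior of $\Omega$ is the double of the right-angled ideal octahedron, so it is hyperbolic of finite volume. Choose an Euler circuit of the graph, and insert $\Psi$ at five of the six vertices with the pairings of the circuit. The result is a tangle $\Theta$ with at most $65$ crossings.

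\begin{lem}\label{lem:theta}
\begin{itemize}
\item[(1)] $\Theta$ is prime. Its self-homeomorphisms induce only finitely many isotopy classes of homeomorphisms of its four-pointed boundary sphere.
\item[(2)] If either strand of $\Theta$ is erased, the other is knotted.
\item[(3)] Neither a hyperbolic link nor the trivial knot contains $\Theta$ as a subtangle.
\end{itemize}
\end{lem}

\begin{proof}
(1) Primeness follows from (O1). By (O3), a self-homeomorphism preserves the unique hyperbolic piece $\Omega$ up to isotopy. Finiteness follows from Mostow--Prasad rigidity.

(2) The five vertices span a connected graph, so some copy of $\Psi$ meets both strands. After one strand is erased, this copy gives a trefoil summand of the other.

(3) Suppose that a link contains $\Theta$. Shrink the five copies of $\Psi$ to vertices. The component containing them is a wheel with four spokes, together with two more edges which pair the vertices of the rim. No vertex is a cut point of this graph. A compressing disk for the boundary of a copy of $\Psi$, lying outside all five copies, would make its vertex a cut point. So the five punctured spheres are incompressible on both sides. By van Kampen's theorem, the link group contains the trefoil group. That group is non-abelian and has non-trivial center, so it embeds neither in $\Z$ nor in a hyperbolic link group.
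\end{proof}

Let $R$ be a patch whose boundary circles meet $D$ in $b_1,\dots,b_h$ points. Each $b_i$ is even and at least four. Put $b=b(R)$. We construct a plane graph in $R$, called the \emph{frame}.

Take a \emph{base cycle} with vertices $u_1,\dots,u_b$, and double each edge $u_{2i}u_{2i+1}$, with indices modulo $b$. Divide the vertices, starting at $u_1$, into consecutive blocks of lengths $b_1,\dots,b_h$. On one side of the base cycle, join all the vertices of each block to a new point by \emph{spokes}. Enlarge the $i$th new point to a \emph{ring}, a cycle with $b_i$ vertices surrounding a hole, and join each ring vertex to the boundary of the hole by a \emph{leg}. Identify the sphere minus the holes with $R$, so that the legs end at $D\cap\partial R$. The frame has $2b$ vertices, all of degree four, and no crossings. We fix one frame in one model of each abstract diagram, and transport it to every patch with that abstract diagram.

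The \emph{core} is the frame without its legs. A \emph{spine} is a connected subgraph of the core which contains all the vertices and cuts $R$ into $h$ annuli, one for each boundary circle. The legs are spanning arcs of these annuli.

\begin{lem}\label{lem:core}
The core has no cut point, and it remains connected when any two edges are deleted. For each edge of the core there is a spine not containing it.
\end{lem}

\begin{proof}
The core is built from a cycle by repeatedly attaching paths with distinct ends, so it has no cut point.

Suppose that at most two edges join two complementary non-empty sets of vertices. If the base vertices all lie in one set, the other set contains a whole ring or a proper part of a ring. Then at least four spokes, or two ring edges and a spoke, join the two sets. If the base vertices are divided, the joining edges are two undoubled base edges. But the ends of such an edge lie in one block, and are also connected through its spokes and ring. Both cases are impossible.

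Finally, choose a spanning forest of the dual graph of the core in which each tree contains exactly one hole. Deleting the edges dual to this forest gives a spine. Each edge of the core separates two distinct faces which are not both holes, so the forest can be chosen to contain its dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
For each $R\in\cR$, replace $L\cap(R\times I)$ by the frame in $R\times\{0\}$. We obtain a $4$-valent spatial graph $\Gamma$ with $2b(\cR)\ge8$ vertices, possibly with circle components. Choose an Euler circuit in each component with vertices. In a small \emph{vertex ball} around each vertex, insert $\Theta$ with the pairing of the circuit, using one of three fixed diagrams with at most $66$ crossings. Let $L^*$ be the resulting link. Then (2) holds. If $L$ is a knot, then $\Gamma$ is connected, so (1) holds.

Choose a spine in each frame, and let $\Gamma_0$ be obtained from $\Gamma$ by deleting the core edges outside the spines. Each $R\times I$ is a regular neighborhood of its spine, in which the legs are radial. So there is a homeomorphism $\sigma$ of $S^3$, supported near the sets $R\times I$, which preserves $\Gamma_0$ and shrinks each $R\times I$ into a given neighborhood of its spine. If a compact set misses the spines, then a suitable $\sigma^{-1}$ moves it off all the sets $R\times I$, into the region where $\Gamma_0$ and $L$ coincide.

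\begin{clm}\label{clm:prime}
The link $L^*$ is prime, and the boundaries of the vertex balls are incompressible.
\end{clm}

\begin{proof}
Let $Y$ be the exterior of the vertex balls. By (O1) and Lemma~\ref{lem:theta}, it is enough to show that $Y$ is irreducible and has incompressible boundary.

A compressing disk for $\partial Y$ gives a sphere which meets $\Gamma$ only in one vertex. By parity, it has two of the four half-edges on each side. At least three of these half-edges belong to a core, and they lie on one side since the core has no cut point. So there is no such disk.

Let $S\subset Y$ be a sphere meeting $\Gamma$ in zero or two points. Suppose first that $S$ misses the cores. Then $\sigma^{-1}(S)$ misses the sets $R\times I$. As $L$ is prime, $\sigma^{-1}(S)$ bounds a ball $B$ which misses $L$ or meets it in an unknotted arc. The group of $B\setminus L$ is abelian and the patches are essential, so $B$ contains no $R\times I$. Thus $\sigma(B)$ misses the spines. It also misses the cores, which are connected and disjoint from $S$. It is the required ball.

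Suppose next that $S$ meets a core. By Lemma~\ref{lem:core}, all vertices of this core lie on one side of $S$, so both intersection points lie on one edge $e$. Let $B$ be the ball on the other side, and choose spines not containing $e$. Then $S$ misses $\Gamma_0$. Applying $\sigma^{-1}$ and using that $L$ is non-split, we see that $B$ misses $\Gamma_0$. Hence $B\cap\Gamma$ is a subarc of $e$. This arc is unknotted, because $e$ lies on a cycle of the core and such a cycle is a simple closed curve in $S^2$.
\end{proof}

\begin{clm}\label{clm:balls}
The family of vertex balls is determined by $(S^3,L^*)$ up to isotopy.
\end{clm}

\begin{proof}
By Claim~\ref{clm:prime} and (O3), we may assume that the copy $\Omega_i$ of $\Omega$ in each vertex ball $B_i$ is a piece. Let $B$ be any copy of $\Theta$ in $(S^3,L^*)$ with incompressible boundary. After an isotopy its copy $\Omega_B$ of $\Omega$ is also a piece. It suffices to show that $B$ is one of the $B_i$.

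The complement of $\Omega_B$ has six components. The five contained in $B$ are copies of $\Psi$ and contain no hyperbolic piece. If $\Omega_B=\Omega_i$, then the sixth component is the one which contains the other $\Omega_j$, and so $B=B_i$. Otherwise $\Omega_B$ lies outside every $B_i$, and all the $B_i$ lie in the sixth component. Then $B$ misses the vertex balls, and its two strands lie on edges or circles of $\Gamma$. We show that this is impossible.

If both strands lie on the same core edge, a cycle of the core through this edge is a trivial knot containing $\Theta$. This contradicts Lemma~\ref{lem:theta}(3). If one strand lies on a core edge $e$ and the other does not lie on $e$, then Lemma~\ref{lem:core} gives a cycle of the core through $e$ which avoids the second strand. This trivial knot has a knotted summand by Lemma~\ref{lem:theta}(2), a contradiction. Hence $B$ misses the cores. But then $\sigma^{-1}(B)$ is a copy of $\Theta$ in the hyperbolic link $L$, contrary to Lemma~\ref{lem:theta}(3).
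\end{proof}

We now prove (3). Fix a representative of $L^*$ and its vertex balls, and number the balls. There are at most $2t$ balls, joined by at most $4t$ arcs. For each marked diagram which gives $L^*$, choose an orientation-preserving homeomorphism $f$ from the constructed pair to the fixed one, taking vertex balls to vertex balls. This is possible by Claim~\ref{clm:balls}. The vertex balls of each model frame are parametrized, once and for all, by a standard ball containing a flat cross. We record the following.
\begin{itemize}
\item[(a)] For each numbered ball, the isotopy class of the parametrization of its four-pointed boundary given by $f$.
\item[(b)] The set of arcs which come from core edges. This groups the numbered balls into frames.
\item[(c)] For each group, in the order of their first balls, the abstract diagram of the patch and the vertex of its model frame which is sent to the first ball.
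\end{itemize}
By Lemma~\ref{lem:theta}(1), there are boundedly many choices for each ball in (a). There are at most $2^{4t}$ choices for (b). By Lemma~\ref{lem:count}, the number of choices for (c) is at most
$$\sum_{r\ge1}\ \sum_{t_1+\dots+t_r\le t}\ \prod_i2t_iC_0^{\,t_i}\le(4C_0)^t .$$
So there are at most $C^t$ records, for a suitable constant $C$.

Suppose that $(D,\cR)$ and $(D',\cR')$ have the same record, and put $g=f'^{-1}f$. By (c), the patches correspond under homeomorphisms $\varphi\colon R\to R'$ which preserve the diagrams and the frames. Starting at the first ball of each group and following core edges, we see from (a) that $g$ and $\varphi$ induce the same maps on vertices and half-edges. Again by (a), after an isotopy $g$ agrees with $\varphi\times\mathrm{id}$ on the boundary of each vertex ball. Redefine it to be $\varphi\times\mathrm{id}$ inside these balls. Then $g(\Gamma)=\Gamma'$.

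\begin{clm}\label{clm:ribbon}
After a further isotopy through maps taking $\Gamma$ to $\Gamma'$, the map $g$ agrees with $\varphi\times\mathrm{id}$ on a neighborhood of each core.
\end{clm}

\begin{proof}
The argument extends the one for theta-curves in \cite{KSWZ}. Consider the ribbon surface of the core in $R\times\{0\}$. The image under $g$ of the band along an edge $e$ differs from the corresponding band in $R'\times\{0\}$ by some number $w(e)$ of full twists. We must show that $w(e)=0$.

The annulus along a cycle is planar for both frames, so its boundary curves have linking number zero in both. Since $g$ preserves linking numbers, the sum of $w$ over every cycle is zero. By Lemma~\ref{lem:core} and Menger's theorem, the ends of $e$ are joined by two edge-disjoint paths $Q_1,Q_2$ in the core which avoid $e$. The edges of $Q_1\cup Q_2$ can be partitioned into cycles. Hence
$$w(e)+w(Q_1)=w(e)+w(Q_2)=w(Q_1)+w(Q_2)=0,$$
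and so $w(e)=0$.
\end{proof}

Choose corresponding spines. Let $\sigma$ shrink the sets $R\times I$ into the neighborhoods of Claim~\ref{clm:ribbon}. Extend each $\varphi\times\mathrm{id}$ over a collar of $R\times I$, respecting the arcs which leave it, and use these maps to transport $\sigma$ to a homeomorphism $\sigma'$ preserving $\Gamma_0'$. Then $\sigma'^{-1}g\sigma$ takes $\Gamma_0$ to $\Gamma'_0$ and equals $\varphi\times\mathrm{id}$ on each $R\times I$. Since $\varphi$ preserves the diagrams, a vertical adjustment near the crossings makes this homeomorphism take $L$ to $L'$. The meridians of a patch are represented, up to a common conjugation, by loops in $R\times I$ which run in $R\times\{1\}$ and descend vertically to the edges. So the classes of the patches correspond, and the marked diagrams are equivalent.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We write the proof for knots. For links, replace $H_n$ and $P_n$ by $H'_n$ and $P'_n$ throughout.

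Let $C$ be the constant of Theorem~\ref{thm:frame}, and put $\varepsilon=10^{-3}$. Fix $\delta$ with $0<\delta\le1/160$ and
\begin{equation}\label{eq:delta}
(2\varepsilon\delta)^{-\varepsilon}\ge eC^4 .
\end{equation}
Let $n$ be large, and put
$$m=\lceil\sqrt n/\log n\rceil,\qquad k=\lfloor\varepsilon\delta m\rfloor .$$
Fix a minimal diagram $D$ for each hyperbolic knot with at most $n$ crossings. Call the knot \emph{ample} if $D$ has at least $n/\log^2n$ essential crossings and $m(D)\ge m$. Let $H_n^{+}$ be the number of ample knots. By Lemmas~\ref{lem:essential} and~\ref{lem:sites},
\begin{equation}\label{eq:few}
H_n-H_n^{+}\le\exp(O(n/\log n)).
\end{equation}

\begin{clm}\label{clm:remove}
If $n$ is large, the diagram of an ample knot has a set $\cR_0$ of disjoint essential supporting patches, each with more than one crossing, such that $s=c(\cR_0)$ satisfies
$$\delta m\le s\le2\delta m\qquad\text{and}\qquad b(\cR_0)\le\varepsilon s .$$
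\end{clm}

\begin{proof}
By Lipton and Tarjan \cite{LT}, from a planar graph with at most $n$ vertices one can delete $O(n/\sqrt j)$ vertices so that each remaining component has at most $j$ vertices. Apply this to $D$ with $j=\lceil\log^6n\rceil$. The sum of $\partial X$ over the remaining components $X$ is $O(n/\log^3n)$. Hence the deleted crossings, together with the crossings in components with $2\,\partial X>\varepsilon\,\sharp X$, number $O(n/\log^3n)$.

So at least $n/(2\log^2n)$ essential crossings lie in components with $2\,\partial X\le\varepsilon\,\sharp X$. Choose such components one at a time, each containing an essential crossing, until they contain at least $\delta m$ crossings in all. They then contain at most $\delta m+j\le2\delta m$. Each has $\partial X>0$, since $D$ is connected and has more than $j$ crossings, and so each has more than one crossing. Their supporting patches are disjoint, and (\ref{eq:support}) gives the bound on $b(\cR_0)$.
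\end{proof}

Fix $\cR_0$ for each ample knot. At most $4s$ edges of $D$ are incident to crossings in $\cR_0$. So at most $40s\le m/2$ triangles of $T$ have a vertex on such an edge. The sites of the other triangles miss $\cR_0$, if the disks and bands are taken thin enough. Thus we can fix $\lceil m/2\rceil$ essential sites of distinct classes, disjoint from one another and from $\cR_0$.

Let $\cR$ consist of $\cR_0$ and any $k$ of these sites. Since $k\le\varepsilon s$, we have
$$b(\cR)\le\varepsilon s+6k\le7\varepsilon s,\qquad
c(\cR)+b(\cR)\le s+8\varepsilon s\le4\delta m .$$
By Theorem~\ref{thm:frame}(1) and (2), the marked diagram $(D,\cR)$ gives a prime knot with at most
$$n-s+132\cdot7\varepsilon s\le n$$
crossings. By Theorem~\ref{thm:frame}(3), all the marked diagrams obtained in this way lie in at most $C^{4\delta m}P_n$ equivalence classes.

If two of them are equivalent, they come from the same knot, and so they have the same $D$ and $\cR_0$. The sites are exactly the patches with at most one crossing. Hence an automorphism of $G$ takes the classes of the first $k$ sites to the classes of the second $k$ sites. Inner automorphisms fix all classes, and our sites are distinguished by their classes. By Lemma~\ref{lem:hyp}(4), each equivalence class therefore contains $O(n)$ of our marked diagrams. Thus
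$$H_n^{+}\binom{\lceil m/2\rceil}{k}\le O(n)\,C^{4\delta m}P_n .$$
By (\ref{eq:delta}),
$$\binom{\lceil m/2\rceil}{k}\ge\Bigl(\frac m{2k}\Bigr)^k
\ge(2\varepsilon\delta)^{-(\varepsilon\delta m-1)}
\ge2\varepsilon\delta\,(eC^4)^{\delta m}.$$
It follows that $H_n^{+}/P_n=O(ne^{-\delta m})$. By (\ref{eq:lower}) and (\ref{eq:few}), we also have $(H_n-H_n^{+})/P_n\le2^{-n/2}$ for large $n$. So Theorem~\ref{thm:main} holds with $\gamma=\delta/2$.\qed

\section{Remarks on the rate of convergence}

The constant $\gamma$ given by the proof is extremely small, and the estimate says nothing in the range of the knot tables.

For diagrams, as opposed to knot types, Chapman \cite{ChA} proved a pattern theorem with an exponential rate. It does not transfer directly to knot types, because different knots have very different numbers of diagrams with at most $n$ crossings. Thistlethwaite \cite{Ti} and Chapman \cite{ChB} proved that alternating links and alternating knots are exponentially rare. There the minimal diagrams are classified by the flyping theorem. No such classification is available for general hyperbolic links, and Lemma~\ref{lem:sites} and Theorem~\ref{thm:frame} take its place in our argument. The factor $\sqrt n/\log n$ comes from the count of the subspaces $\Lambda$ in Lemma~\ref{lem:sites}.

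\begin{qst}
\begin{itemize}
\item[(1)] Does $H_n/P_n$ decay exponentially in $n$?
\item[(2)] Does the proportion of hyperbolic knots among prime knots with exactly $n$ crossings tend to zero?
\end{itemize}
\end{qst}

Theorem~\ref{thm:main} answers neither question. For (2), the difficulty is that Theorem~\ref{thm:frame} bounds $c(L^*)$ only from above.

\end{document}
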